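\documentclass[reqno,11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{question}{Question}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dist}{dist}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\cf}{\mathcal C_f}
\newcommand{\vf}{\mathcal V_f}
\newcommand{\pf}{\mathcal P_f}
\newcommand{\qf}{\mathcal Q_f}

\title{Thurston eigenvalues equidistribute on the Lyapunov circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the distribution of the Thurston eigenvalues of post-critically finite rational maps of any fixed degree $d$, as the post-critical set grows. The algebraic multiplicity of the eigenvalue $0$ is bounded in terms of $d$. For all but a vanishing proportion of the Galois conjugates $g$ of any such map, the eigenvalues equidistribute, with a power-saving error, on the circle of radius $e^{-L(g)}$, where $L$ is the Lyapunov exponent. This gives a positive answer to a question of Buff--Epstein--Koch. We also show that boundedness in moduli space does not imply a spectral gap, already in degree two.
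\end{abstract}

\section{Introduction}

Let $f\colon\PP\to\PP$ be a post-critically finite rational map of degree $d\ge2$ whose post-critical set $\pf$ has $N\ge5$ points. Thurston's pullback map $\sigma_f$ fixes exactly one point $\star$ of Teichm\"uller space \cite{DH}. The $N-3$ eigenvalues of $d_\star\sigma_f$, counted with algebraic multiplicity, are the \emph{Thurston eigenvalues} of $f$. They lie in the open unit disc.

Buff, Epstein and Koch \cite{BEK} showed that for $z^d+c$ with periodic critical point these eigenvalues satisfy $|\lambda|>1/(4d)$, and that they are dense in an annulus as $c$ varies. They asked whether such a spectral gap reflects boundedness in the moduli space $\mathcal M_d$, and how the spectrum compares with the Lyapunov exponent $L(f)$ of the measure of maximal entropy \cite[Questions~3 and~4]{BEK}.

\begin{question}[Buff--Epstein--Koch]
Is the smallest modulus of a Thurston eigenvalue of $f$ related to $e^{-L(f)}$?
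\end{question}

Bennett and Krieger \cite{BK} recently found quadratic maps with $L(f)\to\infty$ whose eigenvalues all have modulus greater than $1/10$. So no inequality $\min|\lambda|\le Ce^{-L(f)}$ holds for every map. We show that such maps are exceptional within their own Galois orbits: typically, almost every eigenvalue has modulus close to $e^{-L}$.

By Thurston rigidity, $[f]\in\mathcal M_d(\overline\Q)$. Write $\E_{g\sim f}$ for the average over the Galois conjugates $[g]$ of $[f]$. Let $\Sigma(f)$ be the multiset of non-zero Thurston eigenvalues, and put
\[
D_{\rm rad}(f)=\sum_{\lambda\in\Sigma(f)}\bigl|\log|\lambda|+L(f)\bigr|,\qquad
D_{\rm ang}(f)=\sup_J\Bigl|\#\{\lambda\in\Sigma(f):\arg\lambda\in J\}-\frac{|J|}{2\pi}\#\Sigma(f)\Bigr|,
\]
where $J$ runs over the arcs of $\mathbb R/2\pi\mathbb Z$.

\begin{theorem}\label{main}
For each $d\ge2$ there is a constant $C$ such that every post-critically finite rational map $f$ of degree $d$ with $N=|\pf|\ge5$ satisfies
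\begin{enumerate}[(i)]
\item $\#\Sigma(f)\ge N-C$;
\item $\E_{g\sim f}\,D_{\rm rad}(g)\le C\,N^{1/2}(\log N)^2$;
\item $\E_{g\sim f}\,D_{\rm ang}(g)\le C\,N^{3/4}\log N$.
\end{enumerate}
\end{theorem}

There is no hypothesis on the critical portrait, on the size of the Galois orbit, or on the position of $f$ in $\mathcal M_d$. The examples of \cite{BK} show that the average cannot be removed from (ii). Part (i) says that every iterate of $\sigma_f$ has rank at least $N-C$ at $\star$.

Let $\nu_f$ be the probability measure giving equal weight to the $N-3$ eigenvalues, and let $m_r$ be the uniform probability measure on $\{|\lambda|=r\}$.

\begin{corollary}\label{law}
Let $f_n$ be post-critically finite of degree $d$, with $|\mathcal P_{f_n}|\to\infty$. For every continuous function $\psi$ on the closed unit disc,
\[
\E_{g\sim f_n}\Bigl|\int\psi\,d\nu_g-\int\psi\,dm_{e^{-L(g)}}\Bigr|\longrightarrow0 .
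\]
If the $f_n$ are polynomials, then $\E_{g\sim f_n}\nu_g\to m_{1/d}$. If instead each hypersurface of $\mathcal M_d$ defined over $\Q$ contains only finitely many $[f_n]$, then
\[
\E_{g\sim f_n}\,\nu_g\longrightarrow\int_{\mathcal M_d}m_{e^{-L(g)}}\,d\mu_{\rm bif}(g),
\]
where $\mu_{\rm bif}$ is the bifurcation measure, normalised to have mass one.
\end{corollary}

In degree two we also locate the smallest eigenvalue, and we settle the direction of the spectral gap question that remains after \cite{BK}.

\begin{theorem}\label{quad}
For post-critically finite quadratic rational maps the following hold.
\begin{enumerate}[(i)]
\item For each $\varepsilon>0$ there are $c,N_0>0$ such that, if $|\pf|\ge N_0$, then a proportion at least $1-\varepsilon$ of the conjugates $g$ of $f$ satisfy
\[c\,e^{-L(g)}\le\min|\lambda|\le(1+\varepsilon)e^{-L(g)},\]
where $\lambda$ runs over the Thurston eigenvalues of $g$.
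\item On each compact subset of $\mathcal M_2$, the maps whose two critical points are periodic have Thurston eigenvalues bounded away from $0$.
\item Every map whose two critical points are strictly preperiodic is a limit of post-critically finite maps having Thurston eigenvalues $\lambda_n\neq0$ with $\lambda_n\to0$.
\end{enumerate}
\end{theorem}

Part (ii) extends \cite[Proposition~1]{BK} from the curve $C_2$ to all of $\mathcal M_2$. Part (iii) shows that a bounded family need not have a spectral gap.

Two other earlier results are close to ours. Filom \cite{Fil} gave lower bounds for the rank of $d\sigma_f$. These control the geometric multiplicity of $0$, but not its algebraic multiplicity. Bianchi and He \cite{BH} proved that the critical values of $\mu_{\rm bif}$-almost every map have Lyapunov exponent $L(f)$, and they report independent work of Ji and Xie. Post-critically finite maps form a null set, so we need an arithmetic counterpart, which is Proposition~\ref{sums}.\\

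{\bf Strategy of the proof.} The operator $d_\star\sigma_f$ is a weighted shift along $\pf$, with weights $1/f'$, plus an operator of rank at most $6d$ (Section~\ref{Spull}). Each segment of $\pf$ consists of points of canonical height zero, so its energy, summed over all places, is small. This forces the derivative along the segment to grow at the Lyapunov rate, which bounds the characteristic polynomial at every place. Jensen's formula then keeps most eigenvalues from lying outside the circle, and the product formula keeps most non-zero eigenvalues from lying inside it (Section~\ref{Srad}). The estimates use Baker's inequality \cite{Bak} and a regularisation in the spirit of Favre and Rivera-Letelier \cite{FRL}. The last step is modelled on Bilu's theorem \cite{Bilu}.

Heights do not see the eigenvalue $0$. If its multiplicity were unbounded, a limit would give a linear relation between power series attached to infinite backward orbits. In Section~\ref{Szero} we use the Galois action on these orbits, and ramification along wandering critical orbits, to exclude such a relation. Theorem~\ref{quad} is proved in Section~\ref{Squad}.\\

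{\bf Further questions.} Our proof of Theorem~\ref{main}(i) is not effective, and we do not know the best constant there. We expect that the exponent $1/2$ in (ii) is optimal, but we do not prove this.

\section{The Thurston pullback and its characteristic polynomial}\label{Spull}

\subsection{The derivative of the pullback map}

Let $\cf$ and $\vf$ be the sets of critical points and critical values of $f$. Let $\qf$ be the space of meromorphic quadratic differentials with at most simple poles, all in $\pf$. The transpose of $d_\star\sigma_f$ is the pushforward $f_*\colon\qf\to\qf$ \cite[Section~3]{DH}.

A \emph{vector field on $\pf$} is a choice of $u(x)\in T_x\PP$ for each $x\in\pf$. We write $\tilde u$ for any local holomorphic extension. Vector fields pull back by $f^*\xi=(\xi\circ f)/f'$. The pairing $\langle q,u\rangle=\sum_x\Res_x(q\tilde u)$ identifies the dual of $\qf$ with the vector fields on $\pf$ modulo global holomorphic ones.

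The set $\vf\cup f(\vf)$ has at least three points. We choose three of them and normalise them to be $B=\{0,1,\infty\}$. The dual of $\qf$ is then the space $\mathcal U$ of vector fields on $\pf$ that vanish on $B$.

\begin{lemma}\label{transpose}
For $u\in\mathcal U$ there is a unique rational vector field $\xi_u$, holomorphic off $\cf$, such that $\xi_u+f^*\tilde u$ is holomorphic at $\cf$ and vanishes on $B$. It depends only on the values of $u$ on $\vf\cup f(B)$. The transpose of $f_*$ is
\[Au=(\xi_u+f^*\tilde u)|_{\pf}.\]
\end{lemma}

\begin{proof}
The polar parts of a rational vector field can be prescribed freely, and they determine it together with its values at three points. Changing $\tilde u$ by a field vanishing at $f(x)$ changes $f^*\tilde u$ by a holomorphic field vanishing at $x$. So $\xi_u$ and $Au$ are well defined. The residues of $q\xi_u$ sum to zero, and its poles lie in $f^{-1}(\pf)$. Hence
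\[
\langle f_*q,u\rangle=\sum_{x\in f^{-1}(\pf)}\Res_x(q\,f^*\tilde u)=\sum_{x\in f^{-1}(\pf)}\Res_x\bigl(q(\xi_u+f^*\tilde u)\bigr)=\langle q,Au\rangle.\qedhere
\]
\end{proof}

\subsection{Computing the characteristic polynomial}

Call $S\subset\pf$ a \emph{cut set} if it contains $B$, $f(B)$, $\vf$, $\cf\cap\pf$, and every point with two or more preimages in $\pf$. Each point of $\pf\setminus\vf$ has a preimage in $\pf$, so at most $|\vf|$ points have two or more. The smallest cut set therefore has at most $6d$ points.

A cut set meets every cycle in $\pf$. It divides $\pf$ into disjoint \emph{paths}
\[w,\ f(w),\ \dots,\ f^{\ell_w}(w)\qquad(w\in S),\]
where $f^{\ell_w+1}(w)$ is the first return to $S$. If $w\in B\cup\cf$, then $\ell_w=0$.

We identify tangent vectors at finite points with numbers. For $w\in S\setminus B$, let $e_w\in\mathcal U$ equal $1$ at $w$ and $0$ elsewhere, and put $a_w=Ae_w$. The following formula is of the same kind as those used in \cite{BEK,BK}.

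\begin{lemma}\label{det}
With $w$ and $w'$ running over $S\setminus B$,
\[
\Delta(t):=\det(I-tA)=\det\Bigl(\delta_{ww'}-\sum_{n=0}^{\ell_w}\frac{a_{w'}(f^n(w))}{(f^n)'(w)}\,t^{n+1}\Bigr).
\]
\end{lemma}

\begin{proof}
Write $A=T+R$, where $Ru=\sum_wu(w)a_w$. By Lemma~\ref{transpose}, $Tu(x)=u(f(x))/f'(x)$ if $f(x)\notin S$, and $Tu(x)=0$ otherwise. Thus $T$ is nilpotent, and $\Delta(t)=\det(I-t(I-tT)^{-1}R)$. Since $R$ factors through restriction to $S\setminus B$, this determinant can be computed on those coordinates.
\end{proof}

\section{The radius of the spectrum}\label{Srad}

In this section we prove parts (ii) and (iii) of Theorem~\ref{main}. Constants $C$ depend only on $d$, and $S$ is the smallest cut set.

\subsection{Heights and Green's functions}

Post-critically finite maps other than flexible Latt\`es maps have bounded height in $\mathcal M_d(\overline\Q)$ \cite[Theorem~1.1]{BIJL}. A class of bounded height has a representative of bounded height \cite[Chapter~6]{Sil}. The preperiodic points of that representative also have bounded height, so normalising $B$ preserves the bound. We may therefore assume that $f$ has a homogeneous lift $F$ with resultant $1$ whose coefficients have height at most $C$. Factor $\det DF(X)=\prod_{j=1}^{2d-2}X\wedge C_j$, where the $C_j$ are lifts of the critical points $c_j$ and also have bounded height.

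Let $K$ be a number field containing these data, $\pf$ and the eigenvalues. Give each place $v$ the weight $\omega_v=[K_v:\Q_v]/[K:\Q]$. The symbol $b_v$ denotes a non-negative function of $v$ with
\[\sum_v\omega_vb_v\le C.\]
It may depend on $f$ and may change from line to line. An example is $\bigl|\log|\alpha|_v\bigr|$ for any $\alpha\ne0$ of bounded height.

We use the maximum norm on $\C_v^2$, and write $X,Y$ for lifts of $x,y\in\PP(\C_v)$. The function $\varphi_v(x)=\log\|F(X)\|-d\log\|X\|$ satisfies $|\varphi_v|\le b_v$. Put
\begin{gather*}
G_v(X)=\log\|X\|+\sum_{j\ge0}d^{-j-1}\varphi_v(f^j(x)),\qquad L_v=\sum_jG_v(C_j)-\log|d|_v,\\
g_v(x,y)=-\log|X\wedge Y|_v+G_v(X)+G_v(Y).
\end{gather*}
Then $|L_v|\le b_v$. At an archimedean place, $L_v$ is the Lyapunov exponent of the corresponding conjugate of $f$ \cite[Corollary~1.6]{DeM}. Preperiodic points have canonical height zero, so the product formula gives
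\begin{equation}\label{pf}
\sum_v\omega_vL_v=0,\qquad\sum_v\omega_vg_v(x,y)=0\quad\text{for distinct preperiodic }x,y\in\PP(K).
\end{equation}
The identities $\det DF(x,1)=d\,F_2(x,1)^2f'(x)$ and $G_v\circ F=dG_v$ give
\begin{equation}\label{deriv}
\log|f'(x)|_v=L_v-\sum_jg_v(x,c_j)+2g_v(f(x),\infty)-2g_v(x,\infty)
\end{equation}
whenever $x$ is not critical and $x,f(x)\neq\infty$.

The next lemma is due to Baker \cite{Bak}. We recall the proof because we need the dependence on $f$ and $v$.

\begin{lemma}\label{baker}
For distinct $x_1,\dots,x_n\in\PP(\C_v)$ we have $\sum_{i\ne j}g_v(x_i,x_j)\ge-b_v\,n\log n$.
\end{lemma}

\begin{proof}
First let $n=d^k$. Consider the $n$ forms $\prod_{j<k}p_j(F^j(X))$, where each $p_j$ is a monomial of degree $d-1$. Over any field in which the resultant is non-zero, the polynomial ring is free over its subring generated by $F_1,F_2$, with generators in degrees at most $2d-2$. By induction on $k$, our forms are then a basis of the forms of degree $n-1$. Their determinant with respect to the monomial basis is therefore, up to sign, a power of the resultant, and so equals $\pm1$.

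Each of these forms has logarithmic size at most $(n-1)G_v(X)+kb_v$ at $X$. Computing the Vandermonde determinant in this basis gives
\[
\sum_{i<j}\log|X_i\wedge X_j|_v\le(n-1)\sum_iG_v(X_i)+b_v\,n\log n,
\]
as required. For $d\le d^k\le n<d^{k+1}$, average over the subsets of size $d^k$. For $n<d$, use $g_v\ge-b_v$.
\end{proof}

\subsection{Sums along the post-critical set}

Put $m=\lceil\sqrt N\rceil$. For a set $I$ of at most $N$ points, define
\[
E_v(I)=\sum_{x\ne y\in I}g_v(x,y)+b_v|I|\log N ,
\]
with $b_v$ twice the function in Lemma~\ref{baker}. Then $E_v(I)\ge0$.

\begin{lemma}\label{reg}
For every $c\notin I$,
\[-\sum_{x\in I}g_v(x,c)\le\frac{E_v(I)}{2m}+b_v\,m\log N .\]
\end{lemma}

\begin{proof}
The map $f$ is $e^{b_v}$-Lipschitz for the chordal metric. The function $\varphi_v$ is $e^{b_v}$-Lipschitz if $v$ is archimedean, and otherwise it is constant on discs of radius less than $e^{-b_v}$. Truncate the series for $G_v$ after $\lceil\log_dN\rceil$ terms. We obtain $\varepsilon\in(0,1]$ in the value group, with $\log(1/\varepsilon)\le b_v\log N$, such that
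\[
|G_v(Y)-G_v(Z)|\le b_v/N\quad\text{whenever }\|Z\|=1\le\|Y\|\text{ and }\|Y-Z\|\le\varepsilon .
\]
At places of good reduction we take $\varepsilon=1$.

Lift $c$ to $Z$ with $\|Z\|=1$, and choose a standard basis vector $Z'$ with $|Z\wedge Z'|_v=1$. Put $Y_j=Z+\theta_jZ'$, where $\theta_1,\dots,\theta_m$ are the $m$th roots of a number $\theta$. The product $\prod_{x\in I}\prod_jX\wedge Y_j$ is a polynomial in $\theta$. By the maximum principle, there is $\theta$ with $|\theta|_v=\varepsilon^m$ at which its absolute value is at least its absolute value at $0$. The corresponding points $y_j$ are distinct, lie outside $I$, and satisfy
\[
\frac1m\sum_j\sum_{x\in I}g_v(x,y_j)\le\sum_{x\in I}g_v(x,c)+b_v,\qquad
\sum_{j\ne l}g_v(y_j,y_l)\le b_v\,m^2\log N .
\]
The second bound uses $\prod_{j\ne l}|\theta_j-\theta_l|_v=\varepsilon^{m(m-1)}|m|_v^m$. Now apply Lemma~\ref{baker} to $I\cup\{y_1,\dots,y_m\}$ and divide by $2m$.
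\end{proof}

\begin{proposition}\label{sums}
Let $c,x_1,\dots,x_n\in\PP(K)$ be distinct preperiodic points, with $n\le N$. Then
\[
\sum_v\omega_v\max_J\Bigl|\sum_{i\in J}g_v(x_i,c)\Bigr|\le C\sqrt N(\log N)^2,
\]
where $J$ runs over the subintervals of $\{1,\dots,n\}$.
\end{proposition}

\begin{proof}
As in the Rademacher--Menshov inequality, split $J$ into $O(\log N)$ dyadic intervals. By Lemma~\ref{reg}, the sum over $J$ is at least $-U_v$, where
\[
U_v=\frac1{2m}\sum_{I\text{ dyadic}}E_v(\{x_i:i\in I\})+b_v\,m(\log N)^2 .
\]
The dyadic subintervals of $\{1,\dots,n\}$ have total length $O(N\log N)$. So \eqref{pf} gives $\sum_v\omega_vU_v\le C\sqrt N(\log N)^2$.

The full sum $T_v=\sum_ig_v(x_i,c)$ satisfies $T_v\ge-U_v$ and $\sum_v\omega_vT_v=0$. Hence $\sum_v\omega_v|T_v|\le2\sum_v\omega_vU_v$. Finally, the complement of $J$ consists of at most two intervals, so the sum over $J$ is at most $T_v+2U_v$.
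\end{proof}

\subsection{Bounding the eigenvalues}

\begin{proof}[Proof of Theorem~\ref{main}(ii) and (iii)]
For each $c\in\cf\cup\{\infty\}$, list $\pf\setminus\{c\}$ path by path and apply Proposition~\ref{sums}. Let $M_v$ be the sum over $c$ of the resulting maxima, plus $b_v\log N$ for a sufficiently large $b_v$. Then
\[\sum_v\omega_vM_v\le C\sqrt N(\log N)^2.\]
By \eqref{deriv}, for $w\in S\setminus B$ and $n\le\ell_w$,
\[\bigl|\log|(f^n)'(w)|_v-nL_v\bigr|\le CM_v.\]

We also have $\log|a_w(x)|_v\le CM_v$ for all $x\in\pf\setminus B$. Indeed, if $f(x)\notin S$ then $a_w(x)=\xi_{e_w}(x)$. The rational function $\xi_{e_w}$ has bounded degree and height, and its finite poles are critical points. Hence
\[\log|\xi_{e_w}(x)|_v\le b_v+C\sum_{c\in\cf\cup\{\infty\}}|g_v(x,c)|\le CM_v.\]
There are boundedly many other points $x$, and at each of them $a_w(x)$ has bounded height.

The determinant in Lemma~\ref{det} has size at most $6d$. Writing $\Delta(t)=\sum\Delta_kt^k$, we deduce
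\begin{equation}\label{coef}
\log\max_k\bigl(|\Delta_k|_v\,e^{kL_v}\bigr)\le CM_v .
\end{equation}
At archimedean places the same bound holds with a sum in place of the maximum. Since $\Delta(t)=\prod_{\lambda\in\Sigma(f)}(1-\lambda t)$, Jensen's formula and Gauss's lemma give
\[\sum_{\lambda\in\Sigma(f)}\max(0,\log|\lambda|_v+L_v)\le CM_v.\]
For each $\lambda\ne0$ we have $\sum_v\omega_v(\log|\lambda|_v+L_v)=0$, so the positive and negative parts have the same total. Therefore
\begin{equation}\label{adelic}
\sum_v\omega_v\sum_{\lambda\in\Sigma(f)}\bigl|\log|\lambda|_v+L_v\bigr|\le C\sqrt N(\log N)^2 .
\end{equation}
The archimedean part of the left side is $\E_{g\sim f}D_{\rm rad}(g)$, which proves (ii).

By the Erd\H os--Tur\'an inequality \cite{ET}, the angular discrepancy of the roots of $\sum_{k=0}^np_ks^k$, with $p_0p_n\neq0$, is at most $16\bigl(n\log(\sum|p_k|/\sqrt{|p_0p_n|})\bigr)^{1/2}$. Apply it to $\Delta(e^{L_v}s)$ at an archimedean place, corresponding to a conjugate $g$. Here $p_0=1$ and $\bigl|\log|p_n|\bigr|\le D_{\rm rad}(g)$. So \eqref{coef} gives $D_{\rm ang}(g)^2\le CN(M_v+D_{\rm rad}(g))$. Averaging proves (iii).
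\end{proof}

Note that \eqref{adelic} also locates the eigenvalues at the $p$-adic places.

\section{The multiplicity of zero}\label{Szero}

We prove Theorem~\ref{main}(i) by contradiction. Suppose that the multiplicity of $0$ tends to infinity along a sequence $f_\nu$ of degree $d$. Throughout this section $\lambda$ is an indeterminate. A point is \emph{wandering} if it is not preperiodic. A \emph{ray} of a map $h$ is a sequence $\hat x=(x_0,x_1,\dots)$ with $h(x_{j+1})=x_j$. For a vector field $\xi$ with no pole on $\hat x$, put
\[
\Phi(\xi,\hat x)=\sum_{j\ge0}\lambda^j\,Dh^j\bigl(\xi(x_j)\bigr).
\]
This is a power series with coefficients in the tangent space at $x_0$. The map $h$ will be clear from the ray.

\subsection{Passing to a limit}

We take limits along a non-principal ultrafilter. Enlarge the smallest cut set of $f_\nu$ by the paths whose length stays bounded. This gives a cut set $S=S_0\sqcup S_1$ of constant size, with $\ell_w=0$ on $S_0$ and $\ell_w\to\infty$ on $S_1$. In the ultrapower of $\C$ we obtain a map $f$ of degree $d$ and a finite set $S$ with $f(S_0)\subset S$. For $u$ defined on $S$, the definitions of $\xi_u$ and of $Au|_{S_0}$ still apply. These data are defined over a finitely generated field $k$, and we put $\Omega=\overline k$.

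The beginning of each long path becomes the forward orbit of a wandering point $w\in S_1$. These orbits are disjoint and never return to $S$. The end of each long path becomes a ray $\hat x^i$ of $f$, with $f(x_0^i)\in S$. There are $|S_1|$ such rays, and their points are all distinct and non-critical.

Say that $w\in S_1$ has \emph{critical type} if its grand orbit contains a critical point, and \emph{regular type} otherwise. Some $w$ has critical type, since $|\mathcal P_{f_\nu}|\to\infty$. If $w$ has regular type, its grand orbit misses $\vf\cup B\cup f(B)$. Taking successive preimages of $w$ in the post-critical set, we must leave $S$, so this grand orbit contains at least one ray $\hat x^i$.

In Lemma~\ref{det}, put $t=1/\lambda$ and multiply row $w$ by $\lambda^{\ell_w+1}(f_\nu^{\ell_w})'(w)$. The determinant becomes a non-zero multiple of $\det(\lambda-A)$, so its coefficientwise limit is zero. The limiting rows are the linear forms $\lambda u(w)-Au(w)$ for $w\in S_0\setminus B$ and, up to sign,
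\[R_i(u)=f^*u(x^i_0)+\Phi(\xi_u,\hat x^i).\]
Let $\mathcal E$ be the $\Omega(\lambda)$-space of fields $u$ on $S$ that vanish on $B$ and satisfy $Au=\lambda u$ on $S_0$. It has dimension $|S_1|$. We have shown:
\begin{equation}\label{dep}
\text{the $|S_1|$ forms $R_i$ are linearly dependent on }\mathcal E\otimes\Omega((\lambda)).
\end{equation}

\subsection{Related rays}

Call two rays $\hat x^i,\hat x^{i'}$ \emph{related} if the pairs $(x_j^i,x_j^{i'})$ are not Zariski dense in $\PP\times\PP$. This is an equivalence relation. For a class $\alpha$, the tuples $(x^i_j)_{i\in\alpha}$ have one-dimensional Zariski closure, and $f\times\dots\times f$ permutes its one-dimensional components cyclically.

Normalising these components gives a smooth projective curve $X_\alpha$, possibly disconnected, with a finite self-map $h_\alpha$. It also gives finite maps $\pi_i\colon X_\alpha\to\PP$ with $\pi_ih_\alpha=f\pi_i$, and a ray $\hat z^\alpha$ with $\pi_i(z^\alpha_j)=x^i_j$ for large $j$. The return map to each component has degree at least two. We drop $\alpha$ when it is clear, and we record three facts.

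\begin{enumerate}[(a)]
\item \emph{If $\alpha\ne\beta$, no periodic curve of $h_\alpha\times h_\beta$ contains infinitely many points $(z_j^\alpha,z_j^\beta)$.} Otherwise its cycle would contain them all, and the classes would coincide.
\item \emph{If $i\ne i'$ lie in $\alpha$ and $z$ is wandering, then $\pi_i(z)$ and $\pi_{i'}(z)$ have different grand orbits.} Otherwise some identity $f^a\pi_i=f^b\pi_{i'}$ would hold on the orbit of $z$, hence on $X$, and the two rays would meet.
\item \emph{If $\pi_i(z)$ is a wandering critical point of $f$, then $h^n$ is critical at $z$ for large $n$.} This holds because $\pi_ih^n=f^n\pi_i$, and $\pi_i$ is not critical at $h^n(z)$ for large $n$. In particular, $h$ has a wandering critical point.
\end{enumerate}

Let $W_\alpha$ be the finite-dimensional $\Omega$-space spanned by the fields $\pi_i^*\xi_u$, for $i\in\alpha$. There is a finite-dimensional space $H_\alpha\supset W_\alpha$ of rational vector fields such that
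\begin{equation}\label{H}
h^*\theta\in H_\alpha\ \Longrightarrow\ \theta\in H_\alpha .
\end{equation}
To construct it, let the effective divisor $D_0$ bound the poles of $W_\alpha$. Put $D_{n+1}=\max(D_0,D_n')$, where $D_n'$ is the largest divisor with $h^*D_n'\le D_n$. These divisors increase. Their degrees are bounded, because the return maps have degree at least two. So they stabilise, and we take the fields with poles bounded by the limit.

Over any field containing $\Omega(\lambda)$, call an element of $W_\alpha$ a \emph{coboundary} if it equals $h^*\theta-\lambda\theta$ with $\theta$ in $H_\alpha$. The coboundaries form a subspace defined over $\Omega(\lambda)$.

Replace $\hat z^\alpha$ by a tail, so that neither $z_0$ nor any of its iterated preimages is a critical point of $h$ or of a $\pi_i$, or a pole of $H$ or $h^*H$. Enlarge $k$ so that all the finite data above, including $z_0$, are defined over $k$. Identify the tangent space at $z_0$ with $\Omega$, over $k$, and put
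\[\phi_\alpha=\Phi(\,\cdot\,,\hat z^\alpha)\in W_\alpha^*\otimes\Omega((\lambda)),\qquad\phi=(\phi_\alpha)_\alpha.\]
Up to a non-zero factor in $k(\lambda)$, we have
\begin{equation}\label{rows}
R_i(u)=R_i^0(u)+\phi_\alpha(\pi_i^*\xi_u)\qquad(i\in\alpha),
\end{equation}
with $R_i^0$ defined over $k(\lambda)$.

An element $\sigma\in\Gal(\Omega/k)$ sends $\phi_\alpha$ to $\Phi(\cdot,\sigma\hat z^\alpha)$. The series $\Phi(h^*\theta-\lambda\theta,\hat z)$ telescopes to $h^*\theta(z_0)$. Hence $\sigma\phi_\alpha-\phi_\alpha$ lies in the annihilator $V_\alpha$ of the coboundaries. We will show that this is the only algebraic constraint on the conjugates.

\begin{proposition}\label{dense}
The conjugates $\sigma\phi$ are Zariski dense in the affine space $\phi+\prod_\alpha V_\alpha$ over $\Omega((\lambda))$.
\end{proposition}

\subsection{Monodromy of rays}

We first prove a geometric statement. Let $\K$ be a function field in one variable over an algebraically closed field $\Omega_1\supset\Omega$.

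\begin{lemma}\label{mono}
For $j$ in a finite non-empty set, let $(X_j,h_j,W_j)$ be one of the systems above, and let $\Xi_j\in W_j[[\lambda]]$ be a series that is not a coboundary. Let $\hat y^j$ be a ray in $X_j(\overline\K)$ with $y_0^j\in X_j(\K)$ non-constant, and let $\gamma_j\neq0$ be a covector at $y^j_0$ defined over $\K$. Assume that no pair $(y_0^j,y_0^{j'})$ with $j\ne j'$ lies on a periodic curve defined over $\Omega$. Then
\[\sum_j\gamma_j\Phi(\Xi_j,\hat y^j)\notin\K[[\lambda]].\]
\end{lemma}

\begin{proof}
Suppose that the sum lies in $\K[[\lambda]]$.

\emph{Step 1: places where one ray ramifies well before the others.}
Discard the finitely many places $t$ of $\K/\Omega_1$ at which some $y^j_0$ is ramified or lies in the orbit of a preperiodic critical point. Let $n_j(t)\le\infty$ be the least $n\geq1$ such that $y_n^j$ specialises to a critical point under some extension of $t$ to $\overline\K$. Put $n(t)=\min_jn_j(t)$.

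If $n_j(t)=n$, then $y_0^j(t)=h_j^n(c)$ for a wandering critical point $c$. So each finite value of $n(t)$ is taken at boundedly many places. Conversely, fix $j$ and a wandering critical point $c$ of $h_j$. For each $n$ in a suitable arithmetic progression, the non-constant point $y_n^j$ specialises to $c$ over some place of $\K$, and these places are distinct. Hence the finite values of $n(t)$ form a set of positive lower density.

Fix $r\geq1$. Suppose that $n_j(t)=n$ and $n_{j'}(t)=n+r'$, with $j'\ne j$ and $0\le r'\le r$. Then the irreducible curve $\Gamma$ traced out by $(y_0^j,y_0^{j'})$ contains a point $(h_j^n(c),h_{j'}^{n+r'}(c'))$, with $c,c'$ wandering and critical. For fixed $j,j',c,c',r'$, the set of such $n$ has density zero. Otherwise it would contain infinitely many pairs with the same difference $p$. Then $\Gamma$ would meet its image under $(h_j\times h_{j'})^p$ in infinitely many $\Omega$-points, so it would be periodic and defined over $\Omega$.

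There are therefore places $t$ with $n=n_j(t)$ arbitrarily large and $n_{j'}(t)>n+r$ for all $j'\ne j$. We may assume that the same $j$, and the same critical point $c$ to which $y^j_n$ specialises, occur for every $r$. We drop the index $j$.

\emph{Step 2: invariance under inertia.}
The degrees $[\K(y_n):\Omega_1(y_n)]$ do not increase, so they stabilise. From then on, $[\K(y_{n+1}):\K(y_n)]$ is the full number of preimages of $y_n$. Thus for large $n$, every ray $\hat y'$ that agrees with $\hat y$ up to index $n$ is conjugate to $\hat y$ over $\K$.

Take $t$ and $n$ as in Step~1, and an extension of $t$ under which $y_n$ specialises to $c$. Its inertia group fixes all conjugates of the other rays up to index $n+r$. Conjugating our relation, we find that $\Phi(\Xi,\hat y')$ is invariant under inertia modulo $\lambda^{n+r}$, for every such $\hat y'$.

Since $c$ is wandering, there is $n_0\ge1$ such that no iterated preimage of $c$ of depth at least $n_0$ is critical or a pole of $W$. Fix $p\in h^{-n_0}(c)$, and two rays $\hat p,\hat p'$ starting at $p$. Choose a point of $h^{-n_0}(y_n)$ that specialises to $p$. The two rays lift uniquely to rays starting there, and so give two choices of $\hat y'$.

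In suitable formal coordinates, $h^{n+n_0}$ near $p$ is $\varepsilon\mapsto s=\varepsilon^e$, with $e\ge2$, and $s$ is a uniformiser at $t$. The difference of the two series $\Phi(\Xi,\hat y')$ is
\[
\lambda^{n+n_0}\,e\,\varepsilon^{e-1}\delta(\varepsilon)\,\partial_s,\qquad\delta\in\Omega_1[[\varepsilon,\lambda]],\quad\delta(0)=\Phi(\Xi,\hat p)-\Phi(\Xi,\hat p').
\]
Inertia multiplies $\varepsilon$ by any $e$th root of unity. Invariance forces $\delta(0)\equiv0$ modulo $\lambda^{r-n_0}$. As $r$ is arbitrary, $\delta(0)=0$.

\emph{Step 3: $\Xi$ is a coboundary.}
By Step~2, $\Phi(\Xi,\hat q)$ depends only on $q_0$ whenever $q_0$ is an iterated preimage of $p$. Such points are Zariski dense in $X$. Write $\Xi=\sum\Xi_m\lambda^m$ and $\theta_0=0$. Suppose inductively that the coefficient of $\lambda^m$ in $\Phi(\Xi,\hat q)$ is $(\theta_m+\Xi_m)(q_0)$, with $\theta_m\in H$. The next coefficient is
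\[\Xi_{m+1}(q_0)+Dh\bigl((\theta_m+\Xi_m)(q_1)\bigr),\]
and it does not depend on $q_1$. Hence $\theta_m+\Xi_m=h^*\theta_{m+1}$, where $\theta_{m+1}$ is its average over the fibres of $h$. By \eqref{H}, $\theta_{m+1}\in H$, which continues the induction. We obtain $\Xi=(h^*-\lambda)\sum_m\theta_{m+1}\lambda^m$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{dense}]
Suppose that some non-zero polynomial on the affine space vanishes at $\sigma\phi$ for all $\sigma$ in a non-empty open subset of $\Gal(\Omega/k)$. Choose such a polynomial $P$ of least degree. From now on we consider only the classes $\alpha$ on which $P$ depends.

By minimality, no non-zero partial derivative of $P$ vanishes at $\sigma\phi$ on a non-empty open set of $\sigma$. Replace the rays by suitable conjugates, which preserves (a). We may then assume that $P(\sigma\phi)=0$ for all $\sigma$ near $1$, and that the differential of $P$ at $\phi$ is non-zero on each $V_\alpha$. On $V_\alpha$ it is evaluation at some $\Xi_\alpha$ that is not a coboundary. After scaling $P$, we have $\Xi_\alpha\in W_\alpha[[\lambda]]$.

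The points of an infinite backward orbit of $f$ have bounded height. By the Northcott property for finitely generated fields \cite{Mor}, they cannot all be defined over a finite extension of $k$. So there are $\sigma$ arbitrarily near $1$ that move some $\hat z^\alpha$. Let $n=n(\sigma)$ be the largest index such that $\sigma$ fixes every $z^\alpha_n$. Then $\sigma\phi_\alpha-\phi_\alpha=O(\lambda^n)$. Writing $\hat z_{\ge n}$ for the tail from index $n$, Taylor's formula, divided by $\lambda^n$, gives
\[
\sum_\alpha Dh_\alpha^n\bigl[\Phi(\Xi_\alpha,\sigma\hat z^\alpha_{\ge n})-\Phi(\Xi_\alpha,\hat z^\alpha_{\ge n})\bigr]=O(\lambda^{n-O(1)}).
\]

Take an ultralimit along a sequence $\sigma\to1$, so that $n\to\infty$. Over an extension of $\Omega$, we obtain rays $\hat a^\alpha,\hat b^\alpha$ with a common initial point not defined over $\Omega$, and non-zero covectors $\gamma_\alpha$, such that
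\begin{equation}\label{var}
\sum_\alpha\gamma_\alpha\bigl[\Phi(\Xi_\alpha,\hat b^\alpha)-\Phi(\Xi_\alpha,\hat a^\alpha)\bigr]=0 .
\end{equation}
Moreover $\hat a^\alpha\ne\hat b^\alpha$ for some $\alpha$. Discard the other classes, and choose $n_1$ such that $a^\alpha_{n_1}\ne b^\alpha_{n_1}$ for all that remain.

These points and the $\gamma_\alpha$ generate a finitely generated extension of $\Omega$. A general fibration by curves embeds it in a function field $\K$ in one variable over an algebraically closed field $\Omega_1\supset\Omega$, with all these points non-constant. By \eqref{var}, the tails of the $\hat a^\alpha$ and $\hat b^\alpha$ from index $n_1$ satisfy a relation that Lemma~\ref{mono} forbids. It remains to check the hypothesis of that lemma.

A periodic curve over $\Omega$ through $(a^\alpha_{n_1},b^\alpha_{n_1})$ would be mapped into the diagonal, so it would lie in the diagonal, which is false. A periodic curve over $\Omega$ through the initial points of tails from different classes would have an image containing $(a_0^\alpha,a_0^\beta)$. That image would contain infinitely many points $(z_n^\alpha,z_n^\beta)$, contrary to (a).
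\end{proof}

\subsection{A non-zero determinant}

To contradict \eqref{dep}, we now expand at $\lambda=\infty$. Extend each $u\in\mathcal E$ along the forward orbits of $S_1$ by the rule $\lambda u=\xi_u+f^*u$. For $w\in S_1$, define
\[
\tau_w(u)=\lim_{n\to\infty}\frac{u(f^n(w))}{\lambda^n(f^n)'(w)}=u(w)-\sum_{n\ge0}\frac{\xi_u(f^n(w))}{\lambda^{n+1}(f^n)'(w)}\in\Omega((\lambda^{-1})).
\]
This is a formal version of the transversality sum of Tsujii \cite{Tsu}. Together with the forms $u(w)-\lambda^{-1}Au(w)$ for $w\in S_0\setminus B$, the $\tau_w$ have a matrix congruent to the identity modulo $\lambda^{-1}$. They are therefore coordinates on $\mathcal E\otimes\Omega((\lambda^{-1}))$.

\begin{lemma}\label{match}
Let $i_0\in\alpha$, and let $w\in S_1$ have critical type. There are distinct points $w_i\in S_1$ of critical type and non-zero $\beta_i\in\Omega(\lambda)$, for $i\in\alpha$, with $w_{i_0}=w$ and the following property. If $u_i\in\mathcal E$ and $\sum_{i\in\alpha}\pi_i^*\xi_{u_i}$ is a coboundary, then $\sum_{i\in\alpha}\beta_i\tau_{w_i}(u_i)=0$.
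\end{lemma}

\begin{proof}
Let $c$ be a critical point in the grand orbit of $w$. Choose an iterated preimage $z$ of a point of $\pi_{i_0}^{-1}(c)$, such that $z$ is neither a pole of $H$ nor a critical point of any $\pi_i$. By (c), $h^n$ is critical at $z$ for large $n$. Then $f^n$ is critical at each $\pi_i(z)$. So the orbit of $\pi_i(z)$ passes through a point $w_i\in S_1$ of critical type, and the $w_i$ are distinct by (b).

Let $n$ be large, let $x=\pi_i(z)$, and let $\tilde u_i$ be a local extension of $u_i(f^n(x))$. Define $Y_n=\tilde u_i$ and $Y_j=\lambda^{-1}(\xi_{u_i}+f^*Y_{j+1})$. By descending induction, $Y_j$ is holomorphic at $f^j(x)$, and it takes the value $u_i(f^j(x))$ whenever $f^j(x)$ lies in the forward orbit of $S$. At critical points, this uses Lemma~\ref{transpose} and $\vf\subset S$. Thus
\[
Y_0=\sum_{j<n}\lambda^{-j-1}(f^j)^*\xi_{u_i}+\lambda^{-n}(f^n)^*\tilde u_i
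\]
is holomorphic at $x$.

Pull this back by $\pi_i$ and sum over $i$. If $\sum\pi_i^*\xi_{u_i}=h^*\theta-\lambda\theta$, the result is
\[\lambda^{-n}(h^n)^*\Bigl(\theta+\sum_i\pi_i^*\tilde u_i\Bigr)-\theta .\]
It is holomorphic at $z$, where $h^n$ is critical. Hence $\sum_i\pi_i^*u_i=-\theta$ at $h^n(z)$, for all large $n$. Pull this equality back to $h^{n_1}(z)$ for a fixed large $n_1$, divide by $\lambda^n$, and let $n\to\infty$. The right side tends to zero in $\Omega((\lambda^{-1}))$. The left side tends to $\sum\beta_i\tau_{w_i}(u_i)$, where each $\beta_i$ is a non-zero constant times a power of $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
By \eqref{rows}, the determinant of the $R_i$ on $\mathcal E$ is a polynomial in $\phi$ with coefficients in $k(\lambda)$. By \eqref{dep} it vanishes at every $\sigma\phi$. By Proposition~\ref{dense} it vanishes on all of $\phi+\prod V_\alpha$.

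Extend scalars to a compositum of $\Omega((\lambda))$ and $\Omega((\lambda^{-1}))$ over $\Omega(\lambda)$. Let $\mathsf M$ be the matrix of the $R_i$ in the coordinates $\tau_w$, with rows indexed by the rays and columns by $S_1$. The form $(u_i)\mapsto\sum\beta_i\tau_{w_i}(u_i)$ of Lemma~\ref{match} vanishes on the tuples that give coboundaries, so it is induced by an element of $V_\alpha$. Call its matrix, which has entries $\beta_i$ in the positions $(i,w_i)$ and zeros elsewhere, a \emph{matching}. The determinant then vanishes on the affine space $\mathcal A$ obtained by adding to $\mathsf M$ all linear combinations of matchings.

Matchings vanish in the columns of regular type. For such a column $w$, the dual basis vector $u$ is supported on the grand orbit of $w$. There it is nowhere zero and satisfies $\lambda u=f^*u$, and $\xi_u=0$. So the non-zero entries of column $w$ are exactly those in the rows of the rays that lie in this grand orbit. These sets of rows are non-empty and pairwise disjoint. By (b), each contains at most one row from any class.

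We claim that a square submatrix with no zero column of regular type has determinant not identically zero on $\mathcal A$. We argue by induction on its size. If some column of regular type has exactly one non-zero entry, expand along that column. Otherwise each column of regular type has at least two non-zero entries, so the submatrix has a column of critical type. By Lemma~\ref{match}, some matching $\mathsf V$ has a non-zero entry in the submatrix. Let $e\ge1$ be the number of such entries.

For $\mathsf M'\in\mathcal A$, the coefficient of $s^e$ in our minor of $\mathsf M'+s\mathsf V$ is a non-zero multiple of a smaller minor of $\mathsf M'$. It is obtained by deleting the rows and columns of those $e$ entries. The deleted rows lie in one class, so no column of regular type becomes zero. The claim follows by induction. Applied to the whole matrix, it gives the desired contradiction.
\end{proof}

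\begin{proof}[Proof of Corollary~\ref{law}]
The first assertion follows from Theorem~\ref{main} and the uniform continuity of $\psi$. For post-critically finite polynomials, $L=\log d$ \cite{DeM}. Under the last hypothesis, the Galois orbits of the $[f_n]$ equidistribute to $\mu_{\rm bif}$ \cite{YZ,Gau}, and $g\mapsto\int\psi\,dm_{e^{-L(g)}}$ is bounded and continuous on $\mathcal M_d$.
\end{proof}

\section{Quadratic maps in the compact case}\label{Squad}

We now write $f(z)=\mu(z^2)$, with $\mu$ a M\"obius map, and drop the normalisation of $B$. We let $\mu$ range over a compact set, on which all constants may depend. Every compact subset of $\mathcal M_2$ is covered by such a family.

Call $\{a,-a\}\subset\pf$ a \emph{junction}, allowing $a=0$ and $a=\infty$. Each of the two critical values has at most one preimage in $\pf$. Each other point of $\pf$ has one or two. These numbers sum to $N$, so there are exactly two junctions.

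Represent tangent vectors to Teichm\"uller space by fields $u$ on $\pf$ that vanish on $\vf$. As in Lemma~\ref{transpose}, the derivative of $\sigma_f$ is $u\mapsto f^*u$, taken to be zero at critical points. The eigenvalue equation is therefore
\begin{equation}\label{eig}
f^*u=\lambda u+\eta\quad\text{on }\pf,
\end{equation}
with $\eta$ a global holomorphic field.

We may still add to $u$ a multiple of the holomorphic field $\theta$ that vanishes on $\vf$ and satisfies $f^*\theta=z\partial_z$. This adds the same multiple of $z\partial_z-\lambda\theta$ to $\eta$. For $|\lambda|$ less than a small constant $\lambda_0$, exactly one choice gives
\[\eta=(\alpha+\beta z^2)\partial_z.\]
Such a $\lambda$ is thus an eigenvalue if and only if \eqref{eig} has a solution $u\ne0$ with $\eta$ of this form.

At each $y\in\pf\setminus\vf$, with a preimage $y^-\in\pf$, equation \eqref{eig} reads
\begin{equation}\label{rec}
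u(y)=Df\bigl(\lambda u(y^-)+\eta(y^-)\bigr).
\end{equation}
Decreasing $\lambda_0$, we get $\|u\|\le C\|\eta\|$ for the spherical supremum norms. The involution $\iota(z)=-z$ preserves $f^*u$ and sends $\eta$ to $-\eta$. At each junction $\{\pm a\}$ we therefore have
\begin{equation}\label{jun}
2\eta(a)+\lambda(u-\iota^*u)(a)=0 .
\end{equation}

\begin{lemma}\label{gap}
If the junctions are $\{\pm a\}$ and $\{\pm b\}$, then every Thurston eigenvalue satisfies $|\lambda|\ge c\dist(a^2,b^2)$, in the chordal metric.
\end{lemma}

\begin{proof}
We may assume that $|\lambda|<\lambda_0$. By \eqref{jun}, $|\alpha+\beta x^2|/(1+|x|^2)\le C|\lambda|\,\|\eta\|$ for $x=a,b$. Solving for $\alpha$ and $\beta$ gives $\dist(a^2,b^2)\|\eta\|\le C|\lambda|\,\|\eta\|$. Finally $\eta\ne0$, because $u\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quad}]
(i) As in Section~\ref{Srad}, we may choose $\mu$ of bounded height. Then $a^2$ and $b^2$ are distinct points of bounded height. By Markov's inequality, for all but a proportion $\varepsilon/2$ of the conjugates, $\mu$ lies in a compact set and $\dist(a^2,b^2)$ is bounded below, both depending only on $\varepsilon$. Since $e^{-L}\le1$, Lemma~\ref{gap} gives the lower bound. The upper bound follows from Theorem~\ref{main}(i) and (ii).

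(ii) The junctions are $\{0\}$ and $\{\infty\}$, so Lemma~\ref{gap} applies.

(iii) Let $f_0$ be the given map. We use a standard perturbation, as in \cite{BE}. Take a local two-parameter family $f_t=\mu_t(z^2)$ that is finite-to-one to $\mathcal M_2$. The critical points $c_1,c_2$ of $f_0$ land on repelling periodic points $p_1,p_2$, after $k_1,k_2$ steps. By Thurston rigidity, $t=0$ is an isolated solution of the system $f_t^{k_i}(c_i)=p_i(t)$.

Let $x_1(t),x_2(t)$ be holomorphic, with $x_i(0)\notin\mathcal P_{f_0}$. Some iterated preimage of $x_i(t)$ moves holomorphically in a linearising neighbourhood of $p_i(t)$. Pulling it back further gives iterated preimages that converge to $p_i(t)$ uniformly near $t=0$. Isolated solutions persist under perturbation. So there are $t$ arbitrarily near $0$ for which $x_i(t)$ lies in the forward orbit of $c_i$, for $i=1,2$.

Choose a repelling periodic point $a\notin\mathcal P_{f_0}$, with predecessor $a^-$ in its cycle, and choose $w$ with $f_0(w)=-a$. The iterated preimages of $a$ are neither critical nor post-critical, so each moves holomorphically near $t=0$. Also $w^2\ne a^2$, since $f_0(a)$ is periodic and $-a$ is not.

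Choose iterated preimages $b_n^-$ of $w$ that converge to $a^-$, and put $b_n=f_0(b_n^-)$. Then $b_n\to a$, and $b_n\ne\pm a$ for large $n$. Let $w_n$ be the preimage of $-b_n$ near $-w$. By the previous paragraph, there are $t_n\to0$ such that the continuations of $b_n^-$ and $w_n$ lie in the orbits of $c_1$ and $c_2$ under $f_n=f_{t_n}$. We take $t_n$ small enough to preserve the limits above, and keep the same names for the continuations.

The map $f_n$ is post-critically finite, and its post-critical set contains $a^-,w,b_n^-,w_n$ and their images $a,-a,b_n,-b_n$. Its junctions are therefore $\{\pm a\}$ and $\{\pm b_n\}$. In particular, no critical point is post-critical.

Choose a preimage $y^-$ in the post-critical set for each post-critical point $y$ that is not a critical value, using the four just listed. For $|\lambda|<\lambda_0$ and any $(\alpha,\beta)$, the equations \eqref{rec} have a unique solution $u$ vanishing at the critical values. It is linear in $(\alpha,\beta)$, holomorphic in $\lambda$, and uniformly bounded. Equation \eqref{eig} holds if and only if \eqref{jun} holds at $a$ and at $b_n$. So the eigenvalues in the disc $|\lambda|<\lambda_0$ are the zeros of the determinant $D_n(\lambda)$ of the two rows
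\begin{align*}
&2(1,a^2)+\lambda\bigl[f_n'(a^-)\,(1,(a^-)^2)+f_n'(w)\,(1,w^2)\bigr]+O(\lambda^2),\\
&2(1,b_n^2)+\lambda\bigl[f_n'(b_n^-)\,(1,(b_n^-)^2)+f_n'(w_n)\,(1,w_n^2)\bigr]+O(\lambda^2).
\end{align*}
The functions $D_n$ are uniformly bounded. Since $f_0'(-w)=-f_0'(w)$, a subsequence converges to a function
\[D(\lambda)=-4f_0'(w)(w^2-a^2)\lambda+O(\lambda^2),\]
which has a simple zero at $0$. By Hurwitz's theorem, $D_n$ has a zero $\lambda_n\to0$. Finally $\lambda_n\ne0$, because $D_n(0)=4(b_n^2-a^2)\ne0$.
\end{proof}

\end{document}
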